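\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\defeq}{\mathrel{:=}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{C*-superrigid actions on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22A22, 37A20, 37C85, 46L55}

\begin{document}

\begin{abstract}
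We give free minimal actions on closed manifolds which are determined by their C*-algebras among all free differentiable actions of all countable groups.
More precisely, let $\Gamma$ be a torsion-free hyperbolic group with property (T) which is dense in a simply connected compact Lie group $K$.
We prove that an essentially free $C^1$-action is conjugate to $\Gamma\curvearrowright K$ as soon as the reduced C*-algebras of the two transformation groupoids are isomorphic.
The isomorphism is not assumed to preserve the function algebras on the unit spaces.
The main step is an automatic regularity theorem: if a translation action on a compact group has spectral gap, then every measurable equivariant map to a closed manifold with a smooth action factors through a Lie group and is smooth.
As another application, we show that an ergodic volume preserving smooth action of a property (T) group preserves a smooth Riemannian metric if it preserves a measurable one.
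\end{abstract}

\maketitle

\section{Introduction}

How much of an \'etale groupoid $G$ can be recovered from $C^*_r(G)$?
By Renault's theorem \cite{Renault}, an effective groupoid $G$ is determined by the inclusion $C_0(G^{(0)})\subset C^*_r(G)$.
Komura \cite{Komura} extended this to *-homomorphisms.
He showed that a *-homomorphism $\varphi\colon C^*_r(G)\to C^*_r(H)$, with $H$ effective, is described by a closed invariant set, a groupoid homomorphism $\Phi$ and a cocycle $c$, provided that $\varphi$ maps $C_0(G^{(0)})$ onto an ideal of $C_0(H^{(0)})$.
For automorphisms, see also \cite[Proposition 5.7]{Matui}.
Our purpose is to obtain such a rigidity result without any assumption on $\varphi(C_0(G^{(0)}))$.

For von Neumann algebras, results of this kind are known as W*-superrigidity.
There are free probability measure preserving actions which are determined by their crossed products among all free actions of all countable groups \cite{PV10,IoanaBernoulli}.
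For C*-algebras, most known results point in the opposite direction.
Many different Cantor minimal systems have the same crossed product \cite{GPS}, and so do minimal diffeomorphisms of different manifolds \cite{Phillips}.
Cartan subalgebras of classifiable C*-algebras are usually far from unique \cite{LiRenault}, even if one fixes the spectrum \cite{KW}.
There are positive results for uniform Roe algebras \cite{LiRenault,WhiteWillett}, which are neither separable nor simple.
To our knowledge, no free minimal action of an infinite group on a closed manifold was known to be determined by its crossed product among all free smooth actions.

Our main theorem, Theorem \ref{thm main}, provides such actions.
Let $\Gamma$ be a torsion-free hyperbolic group with property (T) which is dense in a simply connected compact Lie group $K$, and put $G\defeq\Gamma\ltimes K$.
For example, one can take suitable lattices of $\mathrm{Sp}(n,1)$ and $K=\mathrm{Sp}(n+1)$.
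Let $H$ be the transformation groupoid of an essentially free $C^1$-action of any countable group on a closed manifold of any dimension, or on a compact invariant subset of a manifold.
We prove that, if there is a *-isomorphism $\varphi\colon C^*_r(G)\to C^*_r(H)$, then the two actions are conjugate.
The conjugacy is a diffeomorphism if the second action is smooth.
Thus, within this class, the separable simple C*-algebra $C^*_r(G)$ remembers the group, the manifold, its smooth structure and the action.
Moreover, we have
\[
\varphi=\Ad u\circ\varphi_{\Phi,c},
\]
where $\varphi_{\Phi,c}$ is an isomorphism of the form considered in \cite{Komura} and $u$ is a unitary in the tracial von Neumann algebra of $H$.
Corollary \ref{cor variants} treats twisted C*-algebras, full C*-algebras and real analytic actions.
We do not treat groupoids $H$ other than transformation groupoids.

The proof has two parts.
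The first part is a combination of known results.
As in \cite{ChifanIoana,LiRenault}, we use a trace to pass to von Neumann algebras.
Then the theorems of Popa--Vaes \cite{PV14} and Ioana--Furman \cite{IoanaProfinite,Furman} yield a measurable equivariant map from $K$ to $H^{(0)}$.
For profinite actions, such a combination appears in \cite{ChifanSinclair}.
This map says nothing about the topology of $H^{(0)}$ a priori, and the measure on $H^{(0)}$ may be singular.
The second part, which is the new one, is Theorem \ref{thm regularity}.
It asserts that, in the presence of spectral gap, a measurable equivariant map from a compact group to a differentiable action is automatically continuous and factors through a Lie group.
Unlike in local rigidity theorems for isometric actions \cite{FisherMargulis}, the second action is not assumed to be close to the first one.
Several classical ideas enter its proof: the exclusion of small subgroups by doubling displacements \cite{BochnerMontgomery}, the non-random filtration of Furstenberg--Kifer \cite{FK}, the pruning of expanders \cite{Upfal} and Kolmogorov's chaining argument.

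Theorem \ref{thm regularity} also has an application to the Zimmer program.
Cocycle superrigidity often produces a measurable invariant Riemannian metric, and a basic problem is to improve it to a smooth one (see \cite{Fisher}).
For volume preserving actions of groups with property (T), Zimmer \cite{Zimmer} showed that such a metric forces discrete spectrum.
In Corollary \ref{cor Zimmer}, we obtain a smooth invariant metric whenever the action is ergodic.

The rest of the paper has two sections.
Section 2 collects the facts that we use about transformation groupoids, orbit equivalence and translation actions.
Section 3 contains the main theorems.
We prove the regularity theorem in Subsection \ref{subsection regularity} and apply it to *-isomorphisms in Subsection \ref{subsection isomorphisms}.

\section{Preliminaries}

Throughout, $\Gamma$ and $\Lambda$ are countable discrete groups.
Manifolds are smooth, Hausdorff, second countable, finite dimensional and without boundary.

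\subsection{Transformation groupoids and their C*-algebras}

Let $\Lambda\curvearrowright X$ be an action on a compact metrizable space.
Its transformation groupoid $H=\Lambda\ltimes X$ is an \'etale groupoid with $H^{(0)}=X$.
The algebras $C^*_r(H)$ and $C^*(H)$ are the reduced and the full crossed product.
They are densely spanned by the elements $fu_g$, where $f\in C(X)$ and $g\in\Lambda$.
We write $\Fix(g)\defeq\{x\in X\mid gx=x\}$.

\begin{defi}
Let $r\in\{1,\infty\}$.
We call $\Lambda\curvearrowright X$ a \emph{$C^r$-action} if $X$ is a compact invariant subset of a manifold $N$ on which $\Lambda$ acts by $C^r$-diffeomorphisms.
We call $\Lambda\curvearrowright X$ \emph{essentially free} if $\nu(\Fix(g))=0$ for all $g\neq e$ and all invariant probability measures $\nu$ on $X$.
\end{defi}

The main case is that $X=N$ is a closed manifold.
Free actions are essentially free.

A \emph{conjugacy} from $\Gamma\curvearrowright Y$ to $\Lambda\curvearrowright X$ consists of an isomorphism $\rho\colon\Gamma\to\Lambda$ and a homeomorphism $\psi\colon Y\to X$ with $\psi(\gamma y)=\rho(\gamma)\psi(y)$.
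It defines a groupoid isomorphism $\Phi=\rho\times\psi$.
A character $c\colon\Gamma\to\T$ defines a continuous cocycle on $\Gamma\ltimes Y$.
The associated *-isomorphism $\varphi_{\Phi,c}\colon C^*_r(\Gamma\ltimes Y)\to C^*_r(\Lambda\ltimes X)$ is given by
\[
\varphi_{\Phi,c}(fu_\gamma)=c(\gamma)(f\circ\psi^{-1})u_{\rho(\gamma)}.
\]

An invariant probability measure $\nu$ on $X$ defines a tracial state $\tau_\nu$ by $\tau_\nu(f)=\int f\,d\nu$ and $\tau_\nu(fu_g)=0$ for $g\ne e$.
Its GNS representation generates $L^\infty(X,\nu)\rtimes\Lambda$.
The following fact is well known.

\begin{prop}\label{prop traces}
If $\Lambda\curvearrowright X$ is essentially free, then every tracial state on $C^*_r(\Lambda\ltimes X)$ or $C^*(\Lambda\ltimes X)$ is of the form $\tau_\nu$.
\end{prop}

\begin{proof}
A tracial state $\tau$ restricts to an invariant measure $\nu$.
Let $g\neq e$.
If $f\geq0$ is supported in an open set $U$ with $gU\cap U=\emptyset$, then $\tau(fu_g)=\tau(f^{1/2}u_gf^{1/2})=0$.
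Such functions span $C_c(X\setminus\Fix(g))$, which is dense in $L^2(\nu)$.
Since $|\tau(fu_g)|\leq\|f\|_{L^2(\nu)}$, we obtain $\tau=\tau_\nu$.
\end{proof}

\subsection{Orbit equivalence}

An orbit equivalence between probability measure preserving actions is an isomorphism of the probability spaces which maps orbits onto orbits, after discarding null sets.
The next theorem is the uniqueness of Cartan subalgebras due to Popa and Vaes, combined with the correspondence of \cite{FeldmanMoore}.

\begin{thm}[{\cite[Theorem 1.1]{PV14}}]\label{thm PV}
Let $\Gamma\curvearrowright(Y,m)$ and $\Lambda\curvearrowright(X,\nu)$ be probability measure preserving actions which are free almost everywhere.
Assume that $\Gamma$ is a non-elementary hyperbolic group and acts ergodically.
Then, for every *-isomorphism $\varphi\colon L^\infty(Y)\rtimes\Gamma\to L^\infty(X)\rtimes\Lambda$, there are a unitary $u$ and an orbit equivalence $\theta\colon Y\to X$ such that $u\varphi(f)u^*=f\circ\theta^{-1}$ for all $f\in L^\infty(Y)$.
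The same holds if the second crossed product is twisted by a $2$-cocycle.
\end{thm}

\subsection{Translation actions}\label{subsection translation}

Let $K$ be a compact metrizable group with Haar probability measure $m$.
A homomorphism $\Gamma\to K$ with dense image defines a \emph{translation action} $\Gamma\curvearrowright K$ by left multiplication.
It is minimal, and $m$ is its only invariant probability measure.
It commutes with right translations.
For every measurable function $f$ on $K$, the map $t\mapsto f(\,\cdot\,t)$ is continuous for convergence in measure.

Let $\mu$ be a finitely supported symmetric probability measure on $\Gamma$.
For a function $f$ on any $\Gamma$-space, put
\[
Pf(z)\defeq\sum_\gamma\mu(\gamma)f(\gamma z).
\]
We say that $\Gamma\curvearrowright K$ has \emph{spectral gap} if there are such a measure $\mu$ and $0<\kappa<1$ with $\|Pf\|_2\leq\kappa\|f\|_2$ for all $f\in L^2(K)$ of mean zero.
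This holds if $\Gamma$ has property (T).
Spectral gap implies that $P^nf\to\int f\,dm$ uniformly for every $f\in C(K)$.
Indeed, this is clear on finite dimensional invariant subspaces, and these span a dense subspace by the Peter--Weyl theorem.

We will use the ultrapower (Loeb) probability space $(K^\omega,m^\omega)$ along a free ultrafilter $\omega$ on $\N$.
Every measurable subset of $K^\omega$ agrees almost everywhere with an ultraproduct of measurable subsets of $K$.
Hence spectral gap implies that $\Gamma\curvearrowright K^\omega$ is ergodic.
A family of measurable maps $f_i$ into a Euclidean space is \emph{tight} if $\sup_i m(|f_i|\geq s)\to0$ as $s\to\infty$.
A tight sequence $(f_n)_n$ defines a measurable map $(k_n)_n\mapsto\lim_\omega f_n(k_n)$ on $K^\omega$.
This construction is compatible with the complete metric $\int\min(1,|f-f'|)$ of convergence in measure.

Finally, we recall Furman's version of Ioana's cocycle superrigidity theorem \cite{IoanaProfinite}.

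\begin{thm}[{\cite[Theorem 5.21]{Furman}}]\label{thm Furman}
Let $\Gamma$ be a dense subgroup with property (T) of a connected, simply connected compact Lie group $K$.
For every measurable cocycle $w\colon\Gamma\times K\to\Lambda$, there are a homomorphism $\rho\colon\Gamma\to\Lambda$ and a measurable map $h\colon K\to\Lambda$ such that $w(\gamma,k)=h(\gamma k)^{-1}\rho(\gamma)h(k)$ almost everywhere.
\end{thm}

\section{Main theorems}

\subsection{Equivariant maps from compact groups to manifolds}\label{subsection regularity}

This subsection is devoted to the following theorem.

\begin{thm}\label{thm regularity}
Let $\Gamma\curvearrowright K$ be a translation action with spectral gap on a compact metrizable group, and let $\Gamma\curvearrowright X\subset N$ be a $C^1$-action.
Let $\psi\colon K\to X$ be a Borel map such that $\psi(\gamma k)=\gamma\psi(k)$ for all $\gamma\in\Gamma$ and almost all $k\in K$.
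Consider the closed subgroup
\[
L\defeq\{t\in K\mid \psi(kt)=\psi(k)\text{ for almost all }k\in K\}.
\]
Then the following hold.
\begin{enumerate}
\item $L$ contains a closed normal subgroup $K_0$ of $K$ such that $K/K_0$ is a Lie group. In particular, $K/L$ is a closed manifold.
\item After a modification on a null set, $\psi$ is continuous and induces a homeomorphism from $K/L$ onto $\psi(K)$.
\item If $\Gamma\curvearrowright X$ is a $C^\infty$-action, then the induced map $K/L\to N$ is a $C^\infty$-embedding.
\end{enumerate}
\end{thm}

The idea is to study the increments $\psi(kt)-\psi(k)$ for small $t$.
After rescaling, they are almost invariant under the derivative of the action, and spectral gap forces them to be close to invariant vector fields.
This gives (1) and a H\"older estimate in measure.
Next we show that the random walk does not contract distances exponentially.
Since it expands sets exponentially, large increments must be very rare, and this gives (2).

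We fix the notation for the proof.
Let $\mu$, $P$ and $\kappa$ be as in Subsection \ref{subsection translation}, and put $S\defeq\supp\mu$ and $\nu\defeq\psi_*m$.
The subgroup generated by $S$ acts ergodically and hence has dense image in $K$.
So we may assume that $S$ generates $\Gamma$.
Replacing $N$ with $N\times\R$ if necessary, we may assume $\dim N\geq1$.
We embed $N$ in a Euclidean space with norm $|\cdot|$ and write $\Pi_y$ for the orthogonal projection onto $T_yN$.
Since $X$ is compact, there is $\ell>0$ such that
\[
|\gamma y-\gamma y'|\leq e^\ell|y-y'|,\qquad\|D_y\gamma\|\leq e^\ell\qquad(\gamma\in S,\ y,y'\in X).
\]
Moreover, for each $\gamma\in\Gamma$, we have
\begin{equation}\label{eq Taylor}
\begin{aligned}
y'-y&=\Pi_y(y'-y)+o(|y'-y|),\\
\gamma y'-\gamma y&=D_y\gamma\,\Pi_y(y'-y)+o(|y'-y|)
\end{aligned}
\end{equation}
uniformly in $y,y'\in X$.
By an \emph{invariant field along $\psi$}, we mean a measurable map $\zeta$ such that $\zeta(k)\in T_{\psi(k)}N$ and $\zeta(\gamma k)=D_{\psi(k)}\gamma\,\zeta(k)$ almost everywhere.

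For $t\in K$, put
\[
\xi_t(k)\defeq\psi(kt)-\psi(k).
\]
The zero set of $\xi_t$ is $\Gamma$-invariant.
Hence $\xi_t\neq0$ almost everywhere if $t\notin L$.

\begin{lem}\label{lem variance}
For $t\notin L$, the function $\log|\xi_t|$ is square integrable.
If we put
\[
\delta(t)\defeq\exp\int\log|\xi_t|\,dm,\qquad\zeta_t\defeq\xi_t/\delta(t),
\]
then $\log|\zeta_t|$ has mean zero and $\|\log|\zeta_t|\|_2\leq\ell/(1-\kappa)$.
\end{lem}

\begin{proof}
The bounded functions $f_n\defeq\max(\log|\xi_t|,-n)$ satisfy $|f_n(\gamma k)-f_n(k)|\leq\ell$ for $\gamma\in S$.
Hence
\[
(1-\kappa)\Big\|f_n-\int f_n\,dm\Big\|_2\leq\|f_n-Pf_n\|_2\leq\ell.
\]
Since $f_n$ converges almost everywhere to the finite function $\log|\xi_t|$, it follows that the means $\int f_n\,dm$ are bounded.
Now let $n\to\infty$.
\end{proof}

In particular, the family $(\zeta_t)_{t\notin L}$ is tight.
We put $\delta(t)\defeq0$ for $t\in L$.
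Note that $\delta(t)\leq\diam X$ for all $t$.

\begin{lem}\label{lem compactness}
Let $t_n\in K\setminus L$ converge to $e$.
Then a subsequence of $(\zeta_{t_n})_n$ converges in measure to an invariant field $\zeta$ along $\psi$.
Moreover, $\zeta\neq0$ almost everywhere and $\int\log|\zeta|\,dm=0$.
\end{lem}

\begin{proof}
We have $\xi_{t_n}\to0$ in measure.
By \eqref{eq Taylor} and tightness, for each $\gamma\in\Gamma$,
\begin{equation}\label{eq almost invariant}
\zeta_{t_n}-\Pi_{\psi}\zeta_{t_n}\to0,\qquad\zeta_{t_n}(\gamma\,\cdot)-D_{\psi}\gamma\,\Pi_\psi\zeta_{t_n}\to0
\end{equation}
in measure.
So every limit point is an invariant field, and the last assertion follows from Lemma \ref{lem variance}.

Suppose that there is no convergent subsequence.
Passing to a subsequence, we may assume that the $\zeta_{t_n}$ are at mutual distance at least $\ep>0$ in the metric of convergence in measure.
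The constant sequence $(\psi)_n$ defines an equivariant map $\psi^\omega\colon K^\omega\to X$.
For $j\in\N$, let $Z_j$ be the map on $K^\omega$ defined by $(\zeta_{t_{n+j}})_n$.
By \eqref{eq almost invariant}, each $Z_j$ is an invariant field along $\psi^\omega$.
The family $(Z_j)_j$ is tight, and its members are at mutual distance at least $\ep$.

By ergodicity of $K^\omega$, finitely many invariant fields along $\psi^\omega$ are either linearly independent almost everywhere or linearly dependent almost everywhere.
Take a maximal family $W_1,\dots,W_r$ of the first kind, so that $r\leq\dim N$.
Then $Z_j=\sum_ia_{ji}W_i$ with measurable functions $a_{ji}$.
These functions are invariant, and hence constant.
The vectors $(a_{ji})_i\in\R^r$ are bounded, since otherwise $|Z_j|\to\infty$ almost everywhere along a subsequence, contrary to tightness.
Therefore $(Z_j)_j$ has a subsequence which converges almost everywhere.
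This is a contradiction.
\end{proof}

\begin{lem}\label{lem doubling}
There is a neighbourhood $W$ of $e$ in $K$ such that $\delta(t^2)\geq2^{3/4}\delta(t)$ for all $t\in W$.
\end{lem}

\begin{proof}
Otherwise, there is a sequence $t_n\to e$ violating the inequality.
Then $t_n\notin L$, and we may assume $\zeta_{t_n}\to\zeta$ as in Lemma \ref{lem compactness}.
Right translations preserve $m$ and are continuous in measure, so $\zeta_{t_n}(\,\cdot\,t_n)\to\zeta$ as well.
Since $\xi_{t^2}(k)=\xi_t(kt)+\xi_t(k)$, we obtain $\xi_{t_n^2}/\delta(t_n)\to2\zeta$ in measure.
Hence $t_n^2\notin L$ for large $n$, and
\[
\log|\zeta_{t_n^2}|+\log\frac{\delta(t_n^2)}{\delta(t_n)}\to\log2+\log|\zeta|
\]
in measure.
The first summands are bounded in $L^2$.
So the second summands, which are constants, are bounded, and the convergence holds in $L^1$.
Integrating, we obtain $\delta(t_n^2)/\delta(t_n)\to2$, a contradiction.
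\end{proof}

\begin{proof}[Proof of Theorem \ref{thm regularity} (1)]
By the Peter--Weyl theorem, $W$ contains a closed normal subgroup $K_0$ such that $K/K_0$ is a Lie group.
For $t\in K_0$, we have $2^{3n/4}\delta(t)\leq\delta(t^{2^n})\leq\diam X$ for all $n$.
Hence $\delta(t)=0$, that is, $t\in L$.
\end{proof}

The map $\psi$ descends almost everywhere to $K/K_0$, and $\Gamma\curvearrowright K/K_0$ has spectral gap.
So from now on we assume that $K$ is a Lie group.
Fix a bi-invariant Riemannian distance $d$ on its identity component.
We have $d(e,t^2)\leq2d(e,t)$.
Applying Lemma \ref{lem doubling} to $t,t^2,t^4,\dots$ as long as $2^id(e,t)$ is less than the radius of a ball contained in $W$, we find $R_1>0$ such that
\begin{equation}\label{eq Holder}
\delta(t)\leq R_1\,d(e,t)^{3/4}
\end{equation}
for all $t$ in the identity component.

Next, we show that no tangent vector is contracted exponentially on average.
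The argument follows Furstenberg and Kifer \cite{FK}.
Define continuous functions $\chi_n$ on $X$ by
\[
\chi_n(y)\defeq\min_{v\in T_yN,\ |v|=1}\ \sum_\gamma\mu^{*n}(\gamma)\log|D_y\gamma\,v|.
\]

\begin{lem}\label{lem no contraction}
For every $\ep>0$, there is $n\geq1$ such that $\int\chi_n\,d\nu>-\ep n$.
\end{lem}

\begin{proof}
Suppose that $\int\chi_n\,d\nu\leq-\ep n$ for all $n$.
The group $\Gamma$ acts continuously on the compact space $Y$ of unit tangent vectors based in $X$.
Put $f(y,v)\defeq\sum_\gamma\mu(\gamma)\log|D_y\gamma\,v|$.
By the chain rule, the sum in the definition of $\chi_n$ is $\sum_{j<n}P^jf(y,v)$.
Choose minimizing vectors $v_n(y)$ in a Borel way, and let $\eta_n$ be the image of $\nu$ under $y\mapsto(y,v_n(y))$.
Let $\eta$ be a weak* limit point of $\frac1n\sum_{j<n}\mu^{*j}*\eta_n$.
Then $\eta$ is $\mu$-stationary, projects to $\nu$, and satisfies $\int f\,d\eta\leq-\ep$.

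Let $\gamma_1,\gamma_2,\dots$ be independent with law $\mu$, and put $g_n\defeq\gamma_n\cdots\gamma_1$.
By the random ergodic theorem (see \cite[Chapters 2 and 3]{BQ}), for $\eta$-almost every $(y,v)$, the sequence $\frac1n\log|D_yg_n\,v|$ converges almost surely to a limit which depends only on $(y,v)$.
The integral of this limit is $\int f\,d\eta$.
Hence the measurable field of subspaces
\[
E(y)\defeq\Big\{v\in T_yN\ \Big|\ \limsup_n\tfrac1n\log|D_yg_n\,v|\leq-\ep\text{ almost surely}\Big\}
\]
is nonzero on a set $X_0\defeq\{E\neq0\}$ with $\nu(X_0)>0$.
Conditioning on $\gamma_1$, we see $D_y\gamma\,E(y)\subset E(\gamma y)$ for $\gamma\in S$.
Since $S$ is symmetric, equality holds and $X_0$ is invariant.

For $y\in X_0$, let $J(\gamma,y)$ be the logarithm of the volume distortion of $D_y\gamma\colon E(y)\to E(\gamma y)$.
Since $\nu$ is invariant, $\gamma\mapsto\int_{X_0}J(\gamma,y)\,d\nu(y)$ is a homomorphism from $\Gamma$ to $\R$.
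Its mean with respect to the symmetric measure $\mu^{*n}$ is therefore zero.
On the other hand, the functions $\frac1nJ(g_n,y)$ are uniformly bounded, and $\limsup_n\frac1nJ(g_n,y)\leq-\ep$ almost surely by Hadamard's inequality.
Fatou's lemma gives $0\leq-\ep\nu(X_0)$, a contradiction.
\end{proof}

The next lemma compares the expansion of sets with the contraction of distances.

\begin{lem}\label{lem constants}
Let $p\geq1$.
There are $T\in\N$, $0<\beta<1$, $a\geq2$, $r_0>0$ and a relatively open set $O\subset X$ with the following properties, where
\[
E^+\defeq\{k\in K\mid P^T1_E(k)\geq\beta/2\}
\]
for Borel sets $E\subset K$.
\begin{enumerate}
\item If $m(E)\leq\beta/4$, then $m(E^+)\leq a^{-p}m(E)$.
\item If $y\in O$, $y'\in X$, $0<s\leq r_0$ and $|y-y'|\geq s$, then
\[
\mu^{*T}(\{\gamma\mid|\gamma y-\gamma y'|\geq s/a\})\geq\beta.
\]
\item $\nu(O)>1-\beta/16$. If $\psi$ is continuous, then $\psi(K)\subset O$.
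\end{enumerate}
\end{lem}

\begin{proof}
Choose $\ep>0$ with $e^{3\ep p}\kappa^2<1$, and take $n$ as in Lemma \ref{lem no contraction}.
For a large multiple $T=jn$, put
\[
\beta\defeq\frac{\ep}{\ell+2\ep},\qquad a\defeq e^{3\ep T},\qquad O\defeq\{y\in X\mid\chi_T(y)>-\ep T\}.
\]
Note that $\beta$ does not depend on $T$.

If $m(E)\leq\beta/4$, then $P^T1_E-m(E)\geq\beta/4$ on $E^+$.
Chebyshev's inequality gives $m(E^+)\leq16\beta^{-2}\kappa^{2T}m(E)$.
This proves (1) for large $T$.

By the chain rule, $\chi_{jn}\geq\sum_{i<j}P^{in}\chi_n$.
The averages $\frac1j\sum_{i<j}P^{in}(\chi_n\circ\psi)$ converge to $\int\chi_n\,d\nu>-\ep n$ in $L^2(K)$, and uniformly if $\psi$ is continuous.
This proves (3) for large $T$.

Fix such a $T$.
Let $y\in O$ and let $v\in T_yN$ be a unit vector.
With respect to $\mu^{*T}$, the function $\gamma\mapsto\log|D_y\gamma\,v|$ is at most $\ell T$ and has mean greater than $-\ep T$.
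Hence it exceeds $-2\ep T$ with probability at least $\beta$.
Applying \eqref{eq Taylor} to the finitely many $\gamma\in S^T$, we find $r_1>0$ such that $|\gamma y-\gamma y'|\geq|y-y'|/a$ with probability at least $\beta$ whenever $y\in O$ and $|y-y'|\leq r_1$.
If $|y-y'|>r_1$, then $|\gamma y-\gamma y'|\geq e^{-\ell T}r_1$ for all $\gamma\in S^T$.
So (2) holds with $r_0\defeq e^{-\ell T}r_1$.
\end{proof}

Given $p$ and the data of Lemma \ref{lem constants}, we call a Borel set $C\subset K$ \emph{thick} if $P^T1_{K\setminus C}\leq\beta/2$ on $C$.

\begin{lem}\label{lem pruning}
To every Borel set $F\subset K$ with $m(F)\leq\beta/8$, one can assign a thick set $C(F)\subset K\setminus F$ with $m(C(F))\geq1-2m(F)$, in such a way that $F\subset F'$ implies $C(F')\subset C(F)$.
\end{lem}

\begin{proof}
Put $E_0\defeq F$ and $E_{n+1}\defeq F\cup E_n^+$.
This sequence is increasing.
Since $a^{-p}\leq1/2$, Lemma \ref{lem constants} (1) gives $m(E_n)\leq2m(F)$ by induction.
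Put $C(F)\defeq K\setminus\bigcup_nE_n$.
For $k\in C(F)$, we have $P^T1_{E_n}(k)<\beta/2$ for all $n$.
Hence $C(F)$ is thick.
The monotonicity is clear from the construction.
\end{proof}

\begin{lem}\label{lem tail}
For each $p\geq1$, there is $R>0$ with the following property.
Let $C\subset K$ be thick and $t,t'\in K$.
Assume that $\psi(kt)\in O$ for all $k\in C$.
Then, for $0<s\leq r_0$,
\[
m(\{k\in C\mid|\psi(kt)-\psi(kt')|\geq s\})\leq\Big(\frac{R\,\delta(t^{-1}t')}{s}\Big)^p.
\]
\end{lem}

\begin{proof}
Denote the set on the left by $U(s)$ and put $\delta\defeq\delta(t^{-1}t')$.
Since $\psi(kt')-\psi(kt)=\xi_{t^{-1}t'}(kt)$, we may assume $\delta>0$.
By Lemma \ref{lem variance}, there is $R_0$, independent of $C$, $t$ and $t'$, such that $m(U(s))\leq\beta/4$ for $s\geq R_0\delta$.

Let $s\leq r_0$.
For almost every $k\in U(s)$, Lemma \ref{lem constants} (2) shows that $|\psi(\gamma kt)-\psi(\gamma kt')|\geq s/a$ with $\mu^{*T}$-probability at least $\beta$.
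The probability that $\gamma k\notin C$ is at most $\beta/2$.
Hence $U(s)\subset U(s/a)^+$ up to a null set.
By Lemma \ref{lem constants} (1), we obtain $m(U(s))\leq a^{-p}m(U(s/a))$ if $s/a\geq R_0\delta$.

Put $R\defeq aR_0$.
The assertion is trivial if $s<R_0\delta$.
Otherwise, let $n\geq0$ be maximal with $s/a^n\geq R_0\delta$.
Then $m(U(s))\leq a^{-np}\leq(R\delta/s)^p$.
\end{proof}

Lemma \ref{lem tail} applies only where we already know that $\psi(kt)\in O$.
For this reason, we have to shrink $C$ at each step of the chaining argument.

\begin{proof}[Proof of Theorem \ref{thm regularity} (2)]
Put $q\defeq\dim K$ and apply the preceding three lemmas with $p\defeq4(2q+1)$.
Let $j_0$ be a large integer, to be chosen below, and let $B\subset K$ be the closed ball of radius $2^{-j_0}$ about $e$.
Choose finite sets
\[
\{e\}=\Delta_{j_0}\subset\Delta_{j_0+1}\subset\cdots\subset B
\]
such that $\Delta_j$ is maximal among the subsets of $B$ with mutual distances greater than $2^{-j}$.
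Then each point of $B$ is within $2^{-j}$ of $\Delta_j$, and $|\Delta_j|$ is at most a constant, depending only on $K$, times $2^{jq}$.
For $j>j_0$, a \emph{pair of level $j$} is a pair $(t,t')\in\Delta_{j-1}\times\Delta_j$ with $d(t,t')\leq2^{4-j}$.
Put $s_j\defeq2^{-j/2}$.
By \eqref{eq Holder}, there is $R_2$, independent of $j$ and $j_0$, such that
\begin{equation}\label{eq sum}
\sum_{(t,t')\text{ of level }j}\Big(\frac{R\,\delta(t^{-1}t')}{s_j}\Big)^p\leq R_2\,2^{2jq}\,2^{-jp/4}=R_2\,2^{-j}.
\end{equation}
Since $O$ is open, there is $0<r\leq r_0$ such that
\[
F\defeq\{k\in K\mid\dist(\psi(k),X\setminus O)\leq r\}
\]
has measure less than $\beta/16$.
Now choose $j_0$ so that $\sum_{j>j_0}s_j\leq r$ and $\sum_{j>j_0}R_2\,2^{-j}\leq\beta/16$.

We construct increasing sets $F_j$ with $m(F_j)\leq\beta/16+\sum_{j_0<i\leq j}R_2\,2^{-i}$, and we write $C_j\defeq C(F_j)$.
Start with $F_{j_0}\defeq F$, and for $j>j_0$ put
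\[
F_j\defeq F_{j-1}\cup\bigcup_{(t,t')\text{ of level }j}\{k\in C_{j-1}\mid|\psi(kt)-\psi(kt')|\geq s_j\}.
\]
To estimate $m(F_j)$, take $k\in C_{j-1}$.
For $j_0<i<j$, we have $k\in C_{i-1}\setminus F_i$, so that $|\psi(kt)-\psi(kt')|<s_i$ for all pairs of level $i$.
Every $t\in\Delta_{j-1}$ is joined to $e$ by a chain consisting of one pair of each of these levels.
Hence $|\psi(kt)-\psi(k)|\leq r$, and $\psi(kt)\in O$ because $k\notin F$.
Thus Lemma \ref{lem tail} applies to $C_{j-1}$ and every pair of level $j$.
By \eqref{eq sum}, $m(F_j\setminus F_{j-1})\leq R_2\,2^{-j}$, as required.

The decreasing intersection $C\defeq\bigcap_jC_j$ has measure at least $1-\beta/4$.
Let $k\in C$, and let $t,t'\in\bigcup_i\Delta_i$ satisfy $d(t,t')\leq2^{-j}$, where $j\geq j_0$.
Passing repeatedly to a nearest point of the previous set, we join $t$ and $t'$ to points $t_j,t_j'\in\Delta_j$ by pairs of distinct levels greater than $j$.
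Both $d(t,t_j)$ and $d(t',t_j')$ are at most $2^{1-j}$, so $(t_j,t_j')$ is a pair of level $j+1$.
Therefore
\[
|\psi(kt)-\psi(kt')|\leq3\sum_{i>j}s_i.
\]
Hence $t\mapsto\psi(kt)$ extends from $\bigcup_i\Delta_i$ to a continuous map $\Psi_k\colon B\to X$.
For each $t\in B$, continuity of translations in measure gives $\Psi_k(t)=\psi(kt)$ for almost all $k\in C$.
By Fubini's theorem, there is $k\in C$ such that $\psi$ agrees almost everywhere on $kB$ with a continuous map.
By equivariance, the same is true on each $\gamma kB$.
The interiors of these sets cover $K$, and the continuous maps agree on their overlaps.
So we may assume that $\psi$ is continuous, and then it is equivariant everywhere.

Finally, for $t\in K$, the set $\{k\mid\psi(kt)=\psi(k)\}$ is closed and invariant.
By minimality, it is $K$ if $t\in L$ and empty otherwise.
Hence $\psi$ induces a continuous injection of the compact space $K/L$.
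\end{proof}

\begin{proof}[Proof of Theorem \ref{thm regularity} (3)]
Now that $\psi$ is continuous, we can apply Lemma \ref{lem tail} with $p=2$ and $C=K$.
Since $|\xi_t|\leq\diam X$, we obtain $R'$ such that $m(|\zeta_t|\geq\sigma)\leq(R'/\sigma)^2$ for all $\sigma>0$ and $t\notin L$.
Hence the $\zeta_t$ are uniformly integrable, and the convergence in Lemma \ref{lem compactness} holds in $L^1$.

Let $v$ be an element of the Lie algebra of $K$ and put $t_n\defeq\exp(v/n)$.
Then $n\xi_{t_n}$ converges in the sense of distributions to the derivative $\partial_v\psi$ along the left invariant vector field $v$.
If $t_n\in L$ for infinitely many $n$, then $\partial_v\psi=0$.
Otherwise, $\zeta_{t_n}\to\zeta\neq0$ in $L^1$ along a subsequence.
Pairing $n\xi_{t_n}=n\delta(t_n)\zeta_{t_n}$ with a smooth function which is not orthogonal to $\zeta$, we see that $n\delta(t_n)$ has a finite limit along this subsequence.
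In both cases, $\partial_v\psi$ is an integrable invariant field along $\psi$.

We regard $TN$ as an open invariant subset of the projective bundle $N'\defeq\mathbb P(TN\oplus\R)$, on which $\Gamma$ acts by $C^\infty$-diffeomorphisms.
The part $X'$ of $N'$ over $X$ is compact, and $\psi_v\defeq(\psi,\partial_v\psi)$ is a measurable equivariant map from $K$ to $X'$.
By (2), we may take $\psi_v$ continuous.
The set $\psi_v^{-1}(N'\setminus TN)$ is closed, invariant and null, hence empty.

Assume that continuous equivariant maps from $K$ are of class $C^r$ for all $C^\infty$-actions.
Applying this to the maps $\psi_v$, we see that all $\partial_v\psi$ are of class $C^r$, so that $\psi$ is of class $C^{r+1}$.
By induction, $\psi$ is smooth.
If $\partial_v\psi$ vanishes at one point, then it vanishes everywhere by minimality, and $v$ belongs to the Lie algebra of $L$.
Hence $K/L\to N$ is an injective immersion of a closed manifold.
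\end{proof}

\begin{rem}
Neither spectral gap nor differentiability can be omitted from Theorem \ref{thm regularity}.
The minimal Cantor set of a Denjoy $C^1$-diffeomorphism is measurably conjugate to an irrational rotation.
A translation action of a free group on an infinite profinite group can have spectral gap, and it extends to an action on $S^2$ by homeomorphisms.
\end{rem}

Before turning to C*-algebras, we record a consequence for smooth actions.

\begin{cor}\label{cor Zimmer}
Let a group $\Gamma$ with property (T) act by $C^\infty$-diffeomorphisms on a closed connected manifold $N$.
Assume that the action preserves a smooth volume and a measurable Riemannian metric.
\begin{enumerate}
\item If the action is ergodic, then it preserves a $C^\infty$ Riemannian metric.
\item If all finite dimensional unitary representations of $\Gamma$ have finite image, then the action factors through a finite group.
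\end{enumerate}
\end{cor}

\begin{proof}
By Zimmer's theorem \cite{Zimmer} (see also \cite{FisherSilberman}), the action has discrete spectrum, that is, $L^2(N)$ is a direct sum of finite dimensional invariant subspaces.
Then almost every ergodic component $\nu$ has discrete spectrum.
By Mackey's theorem \cite{Mackey}, $\nu=\psi_*m$ for a translation action $\Gamma\curvearrowright K$ and a measurable equivariant map $\psi\colon K\to N$.
This translation action has spectral gap by property (T), so Theorem \ref{thm regularity} applies.

In case (1), $\nu$ is the volume and has full support.
Hence $N$ is equivariantly diffeomorphic to $K/L$, which has a $K$-invariant Riemannian metric.

In case (2), the Lie group $K/K_0$ is finite, so almost every orbit is finite.
As $\Gamma$ is finitely generated, it has only countably many subgroups of finite index.
One of them, say $\Gamma_0$, fixes a set of positive volume pointwise.
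At a density point of this set, the derivatives of all elements of $\Gamma_0$ are trivial.
Since $\Gamma_0$ is finitely generated and has no nonzero homomorphism to $\R$, it acts trivially on $N$ by Thurston's stability theorem \cite{Thurston}.
\end{proof}

\begin{rem}
For groups without nontrivial finite quotients, (2) is contained in the argument of Fisher and Silberman \cite{FisherSilberman}.
By cocycle superrigidity, (2) applies to volume preserving actions of $\mathrm{SL}_n(\Z)$, $n\geq3$, in dimension less than $n$.
In this case, the conclusion is a theorem of Brown, Fisher and Hurtado \cite{BFH}, who use homogeneous dynamics and strong property (T).
In Corollary \ref{cor Zimmer}, $\Gamma$ need not be a lattice and the dimension is arbitrary.
\end{rem}

\subsection{*-isomorphisms which are not assumed to preserve $C(G^{(0)})$}\label{subsection isomorphisms}

In this subsection, $K$ is a nontrivial connected, simply connected compact Lie group, and $\Gamma\subset K$ is a dense subgroup which is torsion-free, hyperbolic and has property (T).
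In particular, $\Gamma$ is non-elementary.
We put $G\defeq\Gamma\ltimes K$.
The action is free, minimal and uniquely ergodic.
Hence $C^*_r(G)$ is simple, and $\tau_m$ is its unique tracial state by Proposition \ref{prop traces}.
Such pairs $(\Gamma,K)$ are given in Example \ref{ex lattices}.

\begin{thm}\label{thm main}
Let $\Lambda\curvearrowright X\subset N$ be an essentially free $C^1$-action of a countable group, and put $H\defeq\Lambda\ltimes X$.
Let $\varphi\colon C^*_r(G)\to C^*_r(H)$ be any *-isomorphism.
Then there exist
\begin{enumerate}
\item a conjugacy $\Phi=\rho\times\psi$ from $\Gamma\curvearrowright K$ to $\Lambda\curvearrowright X$,
\item a character $c\colon\Gamma\to\T$, and
\item a unitary $u\in L^\infty(X,\psi_*m)\rtimes\Lambda$
\end{enumerate}
such that $\varphi=\Ad u\circ\varphi_{\Phi,c}$.
In particular, $G$ and $H$ are isomorphic as \'etale groupoids.
If $\Lambda\curvearrowright X$ is a $C^\infty$-action, then $X$ is a submanifold of $N$ and $\psi\colon K\to X$ is a $C^\infty$-diffeomorphism.
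\end{thm}

First, we replace an orbit equivalence with a conjugacy.

\begin{prop}\label{prop OE}
Let $\Lambda\curvearrowright X\subset N$ be an essentially free $C^1$-action with an invariant probability measure $\nu$ such that $\supp\nu=X$.
Let $\theta\colon(K,m)\to(X,\nu)$ be an orbit equivalence.
Then there is a conjugacy $\rho\times\psi$ from $\Gamma\curvearrowright K$ to $\Lambda\curvearrowright X$ such that $\psi_*m=\nu$ and $\psi(k)\in\Lambda\theta(k)$ almost everywhere.
For a $C^\infty$-action, $\psi$ is a $C^\infty$-embedding into $N$.
\end{prop}

\begin{proof}
Define a cocycle $w\colon\Gamma\times K\to\Lambda$ by $\theta(\gamma k)=w(\gamma,k)\theta(k)$.
Take $\rho$ and $h$ as in Theorem \ref{thm Furman}, and put $\psi(k)\defeq h(k)\theta(k)$.
Then $\psi(\gamma k)=\rho(\gamma)\psi(k)$ almost everywhere.
We apply Theorem \ref{thm regularity} to the action of $\Gamma$ on $X$ through $\rho$.
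So we may assume that $\psi$ is continuous and induces an embedding of $K/L$, which is smooth in the $C^\infty$ case.

We claim that $L$ is trivial.
Let $t\in L$.
For almost every $k$, the points $\theta(kt)$ and $\theta(k)$ lie in the same orbit, so that $ktk^{-1}\in\Gamma$.
Since $\Gamma$ is countable, $k\mapsto ktk^{-1}$ is constant on a set of positive measure.
Hence the centralizer of $t$ has positive measure, and it is all of $K$ by connectedness.
Thus $t$ is central in $K$ and belongs to $\Gamma$.
The centre of $K$ is finite and $\Gamma$ is torsion-free, so $t=e$.

Therefore $\psi$ is injective, and so is $\rho$.
The map $\psi\circ\theta^{-1}$ is injective on a conull set, and it is given by elements of $\Lambda$ on the pieces of a countable measurable partition.
Hence it preserves the probability measure $\nu$.
It follows that $\psi_*m=\nu$ and that $\psi$ is an orbit equivalence.
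The compact set $\psi(K)$ is conull, so $\psi(K)=\supp\nu=X$.
Finally, let $g\in\Lambda$.
There is $\gamma\in\Gamma$ such that $g\psi(k)=\psi(\gamma k)=\rho(\gamma)\psi(k)$ on a set of positive measure.
Essential freeness gives $g=\rho(\gamma)$.
Hence $\rho$ is surjective.
\end{proof}

To describe $\varphi$ itself, we need the analogue of Theorem \ref{thm Furman} for $\T$-valued cocycles.
It is proved by the same method.

\begin{lem}\label{lem circle}
Every measurable cocycle $w\colon\Gamma\times K\to\T$ is cohomologous to a character of $\Gamma$.
\end{lem}

\begin{proof}
Define a unitary representation $\pi_w$ on $L^2(K)$ by $\pi_w(\gamma^{-1})f(k)\defeq\overline{w(\gamma,k)}f(\gamma k)$.
By ergodicity, $\pi_w$ has a nonzero invariant vector if and only if $w$ is a coboundary.
Put $w_t(\gamma,k)\defeq w(\gamma,kt)$ and $R_tf(k)\defeq f(kt)$.
As $t\to e$, the constant function $1$ becomes almost invariant under $\pi_{w\overline{w_t}}$.
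By property (T), $w_t$ is cohomologous to $w$ for $t$ near $e$, and hence for all $t$ in the connected group $K$.

Let $\widetilde K$ be the group of unitaries $bR_t$ commuting with $\pi_w$, where $t\in K$ and $b\colon K\to\T$ is measurable.
This is a Polish group which maps onto $K$, and the kernel is $\T$ by ergodicity.
So $\widetilde K$ is a compact Lie group.
Since $K$ is simply connected and semisimple, there is a continuous homomorphic section $t\mapsto b_tR_t$.
We have $b_{ts}(k)=b_t(k)b_s(kt)$ almost everywhere.
By Fubini's theorem, for a suitable $k_0$, the function $b(k_0t)\defeq b_t(k_0)$ satisfies $b_sR_s=b^*R_sb$ for almost all $s$, and hence for all $s$.
Thus $b\pi_wb^*$ commutes with right translations.
It equals $\pi_{w'}$ for a cocycle $w'$ cohomologous to $w$, and $w'(\gamma,k)$ does not depend on $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
By Proposition \ref{prop traces}, $\tau_m\circ\varphi^{-1}=\tau_\nu$ for an invariant probability measure $\nu$ on $X$.
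This trace is faithful, so $\supp\nu=X$.
Moreover, $\varphi$ extends to a *-isomorphism from $M\defeq L^\infty(K)\rtimes\Gamma$ onto $L^\infty(X,\nu)\rtimes\Lambda$.
By Theorem \ref{thm PV}, there are a unitary $u_1$ and an orbit equivalence $\theta$ such that $u_1\varphi(f)u_1^*=f\circ\theta^{-1}$ for $f\in L^\infty(K)$.
Proposition \ref{prop OE} gives a conjugacy $\Phi=\rho\times\psi$ with the asserted regularity.

The transformation $\psi\circ\theta^{-1}$ belongs to the full group of the orbit equivalence relation on $(X,\nu)$.
Hence there is a unitary $u_2$ such that $u_2(f\circ\theta^{-1})u_2^*=f\circ\psi^{-1}$ for all $f\in L^\infty(K)$.
Then
\[
\alpha\defeq\varphi_{\Phi,1}^{-1}\circ\Ad(u_2u_1)\circ\varphi
\]
is an automorphism of $M$ which fixes the maximal abelian subalgebra $L^\infty(K)$ pointwise.
So $\alpha(u_\gamma)=u_\gamma w(\gamma,\cdot)$ for a measurable cocycle $w\colon\Gamma\times K\to\T$.
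By Lemma \ref{lem circle}, $\alpha=\Ad b\circ\varphi_{\mathrm{id},c}$ for a unitary $b\in L^\infty(K)$ and a character $c$.
Thus $\varphi=\Ad u\circ\varphi_{\Phi,c}$ with $u\defeq u_1^*u_2^*(b\circ\psi^{-1})$.
\end{proof}

\begin{cor}
\begin{enumerate}
\item Let $D\subset C^*_r(G)$ be a Cartan subalgebra such that the pair $(C^*_r(G),D)$ is isomorphic to $(C^*_r(\Lambda\ltimes X),C(X))$ for an essentially free $C^1$-action.
Then an automorphism of $C^*_r(G)$ maps $D$ onto $C(K)$.
\item Every automorphism of $C^*_r(G)$ is the product of an automorphism which is inner in $L^\infty(K)\rtimes\Gamma$ and an automorphism which preserves $C(K)$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), let $\varphi$ be an isomorphism of the pairs and take $\varphi_{\Phi,1}^{-1}\circ\varphi$.
For (2), apply Theorem \ref{thm main} with $H=G$.
\end{proof}

The conjugacy can also be obtained under other hypotheses.
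In the last two cases below, essential freeness is not assumed.

\begin{cor}\label{cor variants}
Let $\Lambda\curvearrowright X$ be a $C^1$-action and $H\defeq\Lambda\ltimes X$.
It is conjugate to $\Gamma\curvearrowright K$ in each of the following cases.
\begin{enumerate}
\item The action is essentially free, and $C^*_r(G)\cong C^*_r(H,\Sigma)$ for some twist $\Sigma$ over $H$.
\item The action is minimal, and $C^*(G)\cong C^*(H)$.
\item The action is a faithful real analytic action on a closed connected real analytic manifold, and $C^*_r(G)\cong C^*_r(H)$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) The proof of Proposition \ref{prop traces} applies to sections of the twist supported on bisections.
Hence the first paragraph of the proof of Theorem \ref{thm main} goes through, using the twisted case of Theorem \ref{thm PV}.

(2) By Proposition \ref{prop traces}, $C^*(G)$ has a unique tracial state, and so does $C^*(H)$.
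Let $\nu$ be an invariant probability measure on $X$.
Besides $\tau_\nu$, the von Neumann algebra of the orbit equivalence relation gives the tracial state $fu_g\mapsto\int_{\Fix(g)}f\,d\nu$ on $C^*(H)$.
These two states coincide, so the action is essentially free.
By minimality, $\supp\nu=X$.
Now pass to the GNS representations and apply Theorem \ref{thm PV} and Proposition \ref{prop OE}.

(3) Since $C^*_r(H)$ is simple, the action is minimal.
Suppose that $\nu(\Fix(g))>0$ for some $g\neq e$ and an invariant probability measure $\nu$.
The ring of real analytic functions on $X$ is Noetherian \cite{Frisch}.
Hence the proper zero set $\Fix(g)$ contains a zero set $Z$ which is minimal among those of positive measure.
Distinct translates of $Z$ meet in null sets, so there are only finitely many of them.
Their union is closed, invariant and nowhere dense, contrary to minimality.
Thus the action is essentially free, and Theorem \ref{thm main} applies.
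\end{proof}

\begin{ex}\label{ex lattices}
Let $n\geq2$, and let $\Gamma_1$ be the group of matrices over the Hamilton quaternions with coefficients in $\Z[\sqrt2]$ which preserve the Hermitian form
\[
|x_1|^2+\dots+|x_n|^2-\sqrt2\,|x_{n+1}|^2.
\]
The substitution $\sqrt2\mapsto-\sqrt2$ makes this form positive definite.
Hence $\Gamma_1$ is a cocompact arithmetic lattice in $\mathrm{Sp}(n,1)$, and the substitution embeds $\Gamma_1$ in the simply connected compact group $K\defeq\mathrm{Sp}(n+1)$.
By Selberg's lemma, $\Gamma_1$ has a torsion-free subgroup $\Gamma$ of finite index.
This group is hyperbolic, and it has property (T) by Kostant's theorem (see \cite[Section 3.3]{BHV}).
By the Borel density theorem, $\Gamma$ is Zariski dense in $K$.
Since closed subgroups of $K$ are algebraic, $\Gamma$ is dense in $K$.
Therefore Theorem \ref{thm main} applies.
Up to smooth conjugacy, $\Gamma\curvearrowright\mathrm{Sp}(n+1)$ is the only free smooth action of a countable group on a closed manifold whose reduced crossed product is isomorphic to $C(\mathrm{Sp}(n+1))\rtimes_r\Gamma$.
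\end{ex}

\begin{thebibliography}{99}

\bibitem{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem{BQ} Y.~Benoist and J.-F.~Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem{BochnerMontgomery} S.~Bochner and D.~Montgomery, Locally compact groups of differentiable transformations, \emph{Ann. of Math.} 47 (1946), 639--653.

\bibitem{BFH} A.~Brown, D.~Fisher and S.~Hurtado, Zimmer's conjecture for actions of $\mathrm{SL}(m,\Z)$, \emph{Invent. Math.} 221 (2020), 1001--1060.

\bibitem{ChifanIoana} I.~Chifan and A.~Ioana, Amalgamated free product rigidity for group von Neumann algebras, \emph{Adv. Math.} 329 (2018), 819--850.

\bibitem{ChifanSinclair} I.~Chifan and T.~Sinclair, On the structural theory of II$_1$ factors of negatively curved groups, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46 (2013), 1--33.

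\bibitem{FeldmanMoore} J.~Feldman and C.~C.~Moore, Ergodic equivalence relations, cohomology, and von Neumann algebras II, \emph{Trans. Amer. Math. Soc.} 234 (1977), 325--359.

\bibitem{Fisher} D.~Fisher, Groups acting on manifolds: around the Zimmer program, in \emph{Geometry, rigidity, and group actions}, University of Chicago Press, 2011, 72--157.

\bibitem{FisherMargulis} D.~Fisher and G.~Margulis, Almost isometric actions, property (T), and local rigidity, \emph{Invent. Math.} 162 (2005), 19--80.

\bibitem{FisherSilberman} D.~Fisher and L.~Silberman, Groups not acting on manifolds, \emph{Int. Math. Res. Not.} 2008, Art. ID rnn060.

\bibitem{Frisch} J.~Frisch, Points de platitude d'un morphisme d'espaces analytiques complexes, \emph{Invent. Math.} 4 (1967), 118--138.

\bibitem{Furman} A.~Furman, A survey of measured group theory, in \emph{Geometry, rigidity, and group actions}, University of Chicago Press, 2011, 296--374.

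\bibitem{FK} H.~Furstenberg and Y.~Kifer, Random matrix products and measures on projective spaces, \emph{Israel J. Math.} 46 (1983), 12--32.

\bibitem{GPS} T.~Giordano, I.~F.~Putnam and C.~F.~Skau, Topological orbit equivalence and C*-crossed products, \emph{J. Reine Angew. Math.} 469 (1995), 51--111.

\bibitem{IoanaProfinite} A.~Ioana, Cocycle superrigidity for profinite actions of property (T) groups, \emph{Duke Math. J.} 157 (2011), 337--367.

\bibitem{IoanaBernoulli} A.~Ioana, W*-superrigidity for Bernoulli actions of property (T) groups, \emph{J. Amer. Math. Soc.} 24 (2011), 1175--1226.

\bibitem{Komura} F.~Komura, *-homomorphisms between groupoid C*-algebras, arXiv preprint, 2023.

\bibitem{KW} G.~Kopsacheilis and W.~Winter, Paper-folding models for the CAR algebra, arXiv:2508.04837.

\bibitem{LiRenault} X.~Li and J.~Renault, Cartan subalgebras in C*-algebras. Existence and uniqueness, \emph{Trans. Amer. Math. Soc.} 372 (2019), 1985--2010.

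\bibitem{Mackey} G.~W.~Mackey, Ergodic transformation groups with a pure point spectrum, \emph{Illinois J. Math.} 8 (1964), 593--600.

\bibitem{Matui} H.~Matui, Homology and topological full groups of \'etale groupoids on totally disconnected spaces, \emph{Proc. Lond. Math. Soc.} 104 (2012), 27--56.

\bibitem{Phillips} N.~C.~Phillips, Examples of different minimal diffeomorphisms giving the same C*-algebras, \emph{Israel J. Math.} 160 (2007), 189--217.

\bibitem{PV10} S.~Popa and S.~Vaes, Group measure space decomposition of II$_1$ factors and W*-superrigidity, \emph{Invent. Math.} 182 (2010), 371--417.

\bibitem{PV14} S.~Popa and S.~Vaes, Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups, \emph{J. Reine Angew. Math.} 694 (2014), 215--239.

\bibitem{Renault} J.~Renault, Cartan subalgebras in C*-algebras, \emph{Irish Math. Soc. Bull.} 61 (2008), 29--63.

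\bibitem{Thurston} W.~P.~Thurston, A generalization of the Reeb stability theorem, \emph{Topology} 13 (1974), 347--352.

\bibitem{Upfal} E.~Upfal, Tolerating a linear number of faults in networks of bounded degree, \emph{Inform. and Comput.} 115 (1994), 312--320.

\bibitem{WhiteWillett} S.~White and R.~Willett, Cartan subalgebras in uniform Roe algebras, \emph{Groups Geom. Dyn.} 14 (2020), 949--989.

\bibitem{Zimmer} R.~J.~Zimmer, Spectrum, entropy, and geometric data for smooth actions of Kazhdan groups, \emph{Israel J. Math.} 75 (1991), 65--80.

\end{thebibliography}

\end{document}
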